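\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Ql}{\overline{\Q}_\lambda}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Ag}{\cA_g}
\newcommand{\Agr}{\Ag[r]}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Bad}{Bad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\End}{End}
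\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cx}{cx}

\begin{document}
\title[General hypersurfaces meet almost every isogeny class]{General hypersurfaces in $\Ag$ meet almost every isogeny class over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $g$ large and $p>2g+1$, a general hypersurface in $\Ag$ over $\Fpbar$ meets the isogeny class of almost every principally polarized abelian variety over $\F_q$, as $q\to\infty$. With level structure the result holds in every characteristic and in codimension up to a multiple of $\log g$, and the intersections have the expected size. This is a density one form of a conjecture of Shankar and Tsimerman, and it is the reverse of what happens over number fields. The proof uses an amplifier built from Hecke operators of many different ranks.
\end{abstract}

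\maketitle

\section{Introduction}

We study the following question: \emph{Given a proper closed subvariety $D$ of the moduli space $\Ag$ of principally polarized abelian varieties, how many abelian varieties are isogenous to a point of $D$?} For the Torelli locus, the problem of finding even one which is not goes back to Katz and Oort. The formulation for arbitrary $D$ is due to Poonen (see \cite{CO}).

Over $\overline\Q$, work of Chai--Oort \cite{CO} and Tsimerman \cite{Ts} shows that $D$ misses some isogeny class. Masser--Zannier \cite{MZ} proved that it misses most of them, in a suitable count by height. Shankar--Tsimerman \cite{ST21} proved that $D$ misses some isogeny class over $\overline{\F_p(t)}$, and Lam--Shankar \cite{LS} have since proved a stronger statement of Andr\'e--Pink--Zannier type in that setting.

Over $\Fpbar$ the opposite is expected. Put $d=\dim\Ag=g(g+1)/2$. The roughly $q^d$ points of $\Ag(\F_q)$ fall into roughly $q^{d/2}$ isogeny classes, so a typical class should meet a hypersurface in roughly $q^{d/2-1}$ points. On this basis Shankar--Tsimerman \cite[Conjecture 2.1]{ST18} conjecture that a generically ordinary subvariety of dimension at least $d/2$, with Zariski-dense monodromy, meets every ordinary isogeny class. As evidence, they use sum-product estimates to construct a hypersurface in $X(1)^{270}$ which meets every isogeny class. They also observe that an isogeny class containing a complete curve meets every ample divisor. Neither argument applies to a typical point of $\Ag(\F_q)$. Such a point is simple and ordinary, so its isogeny class is not a product and contains no curve. To our knowledge, no fixed hypersurface in $\Ag$ was known to meet the isogeny classes of a positive proportion of points as $q\to\infty$.

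The goal of this paper is to prove the conjecture with density one for general hypersurfaces, when $g$ is large. Throughout, $\delta=1/(500g^2)$.

\begin{theorem}\label{thm:main}
Let $g\geq 10^{10}$, let $p>2g+1$, and let $w$ be sufficiently large and divisible. There is a dense Zariski-open subset $U$ of the space of Siegel modular forms of level one and weight $w$ over $\Fpbar$ with the following property. If $f\in U$ is defined over $\F_q$ and $D\subset\Ag$ is its divisor, then all but $O_{g,w}(q^{d-\delta})$ of the $g$-dimensional principally polarized abelian varieties over $\F_q$ are $\F_q$-isogenous to a point of $D(\F_q)$.
\end{theorem}

The hypersurface may be kept fixed while $q\to\infty$. Since $\Fpbar$ is countable, it matters that $U$ is open, and not a countable intersection of open sets.

On the moduli space $\Agr$ with level $r$ structure, we have a more precise result which is valid in every characteristic prime to $r$.

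\begin{theorem}\label{thm:level}
Let $c\geq1$, $g\geq10^{10c}$ and $r\geq3$, and let $w$ be sufficiently large. In the space of $c$-tuples of modular forms of level $r$ and weight $w$ over $\Z[\zeta_r,1/r]$, there is an open subscheme $U$, dense in every fiber, with the following property. If $f\in U(\F_q)$ and $D\subset\Agr_{\F_q}$ is its zero scheme, then
\[
\sum_I\Bigl|\,|I\cap D|-q^{-c}|I|\,\Bigr|\ \ll_{g,r,w}\ q^{d-c-\delta},
\]
where $I$ runs over the $\F_q$-isogeny classes in $\Agr(\F_q)$.
\end{theorem}

In other words, the distributions of the Weil polynomial on $D(\F_q)$ and on $\Agr(\F_q)$ are at total variation distance $O(q^{-\delta})$. The theorems of Chebotarev and Deligne compare them only modulo small integers, or at a coarse archimedean scale.

We do not prove the full conjecture. We allow an exceptional set, we need $D$ to be general, and we need $g$ to be very large (we have not optimized the bound). In particular we say nothing about the Jacobian locus in $\cA_4$.

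\subsection{Other results}
Our estimates are uniform in the characteristic, which gives the following.

\begin{theorem}\label{thm:Q}
Let $g\geq10^{10}$ and let $w$ be sufficiently large and divisible. Let $f$ be a modular form of level one and weight $w$ over $\Z$, lying outside a certain proper Zariski-closed set, and let $D$ be its divisor. As $p\to\infty$, the proportion of principally polarized abelian varieties over $\F_p$ which are isogenous to a point of $D(\F_p)$ is $1-O(p^{-\delta})$.
\end{theorem}

By \cite{MZ}, the same hypersurface misses most isogeny classes over $\overline\Q$.

\subsection{Ideas of proofs}
Take $c=1$. A typical $x\in\Ag(\F_q)$ has only boundedly many rational neighbors under a Hecke correspondence of prime level. To find a neighbor on $D$ we must therefore use more than $q$ correspondences. We combine them into an amplifier, in the spirit of Iwaniec--Sarnak \cite{IS}. As in Linnik's ergodic method (see \cite{EMV}), everything then reduces to an upper bound for the number of pairs of neighbors which both lie on $D$, that is, for the number of rational points of $D\cap\tau D$.

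The correspondences $\tau$ have degree far larger than $q$, so the Lang--Weil bound says nothing. However, a correspondence of level $n$ which moves only a subgroup of rank $2j$ has degree about $n^{4gj}$. This exponent is linear in $g$, while the Lefschetz theorem offers a saving whose exponent is quadratic in $g$, provided that $D$ and $\tau D$ are transverse. There are three difficulties.
\begin{enumerate}
\item One hypersurface must be transverse to infinitely many of its translates.
\item Transversality cannot be arranged along the fixed locus of $\tau$. This can have codimension about $jg$, which limits our saving to about $q^{jg/2}$.
\item We need to know that $\tau$ itself does not have too many rational points.
\end{enumerate}

For (1), we use that isogenies of degree prime to $p$ respect the Gauss--Manin connection. Because of this, the relevant Hessians for all $\tau$ are governed by only $O(g^2)$ parameters. Because of (2), correspondences of a single rank supply only a small power of $q$ neighbors. We get around this by using all ranks at once. The saving for a product of correspondences is determined by its factor of \emph{largest} rank, and so we can afford $q^{1/(19j)}$ neighbors of rank $j$ for all $j\leq g/20$ simultaneously. The divergence of the harmonic series then gives more than $q$ neighbors in all. This is the source of the bound on $g$. We treat (3) one isogeny class at a time, by counting ideals in a regular local ring of dimension two.

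\subsection{Structure of paper}
Section 2 contains preliminaries. In Section 3 we show that a general complete intersection is nearly transverse to its Hecke translates, and in Section 4 we count the points on the intersections. Section 5 studies the action of Hecke operators on one isogeny class. The main theorems are proved in Section 6.

\section{Preliminaries on moduli spaces of abelian varieties}

We fix $c\geq 1$, $g\geq10^{10c}$ and $r\geq3$, and we put $d_h=h(h+1)/2$ and $\epsilon=1/(100g^2)$. Implied constants depend only on $g$, $r$ and the weight $w$.

\subsection{Moduli spaces and compactifications}
For $M\geq3$, the scheme $\Ag[M]$ is smooth over $\Z[\zeta_M,1/M]$, with geometrically irreducible fibers. Let $\cH$ be the first de Rham cohomology of the universal abelian scheme, with its connection $\nabla$, its symplectic pairing and its Hodge subbundle $E$. Let $\omega=\det E$. The Kodaira--Spencer map sends a tangent vector $\theta$ to the form $(u,u')\mapsto\langle\nabla_\theta u,u'\rangle$. It identifies the tangent bundle with the bundle of symmetric bilinear forms on $E$.

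We use the following facts (\cite[IV.6.7, V.2.5]{FC}, \cite[6.4.1.1, 7.2.4.1]{Lan}).
\begin{enumerate}
\item The minimal compactification $\Ag[M]^*$ is projective, and $\omega$ extends to an ample line bundle on it. It is stratified by copies of $\cA_h[M]$ for $0\leq h\leq g$, which classify the abelian parts of degenerations. We call $h$ the \emph{genus} of the stratum. The restriction of $\omega$ to a stratum is its own Hodge line bundle.
\item There is a smooth proper toroidal compactification whose boundary is a relative normal crossings divisor. It maps onto $\Ag[M]^*$, and each of its strata maps smoothly onto a stratum of $\Ag[M]^*$.
\end{enumerate}

Fix a subgroup $G\subset\Sp_{2g}(\Z/r)$. It will be trivial for Theorem \ref{thm:level} and the whole group for Theorem \ref{thm:main}. Let $\cM=H^0(\Agr^*,\omega^w)$, where $w$ is a multiple of $|G|$. We take $w$ so large that $\cM$ is projective and commutes with base change, that $\omega^w$ is very ample, and that in each geometric fiber one can prescribe a form modulo the cubes of the maximal ideals at any $2|G|$ points.

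Let $k=\overline\F_q$ with $(q,r)=1$, and fix $\zeta_r\in k$. By a \emph{twist} of $\Agr$ over $\F_q$ we mean the moduli space $X$ of principally polarized $A$ with a symplectic isomorphism $A[r]\simeq\Xi$. Here $\Xi$ is a fixed \'etale form of $(\Z/r)^{2g}$ over $\F_q$, with a perfect alternating pairing into $\mu_r$. A symplectic basis of $\Xi(k)$ identifies $X_k$ with $\Agr_k$.

\subsection{Hecke correspondences}

\begin{defn}
A \emph{type} $\kappa$ is a finite set $S$ of primes not dividing $r$, together with an integer $1\leq j_\ell\leq g/20$ for each $\ell\in S$. Its \emph{rank} is $\max j_\ell$.
\end{defn}

We work over bases on which the primes in $S$ are invertible. Let $X$ be $\Agr$ or a twist. Let $p_1:X_\kappa\to X$ be the finite \'etale cover whose fiber over $A$ consists of the collections $(\Lambda'_\ell)_{\ell\in S}$ of self-dual lattices in $V_\ell A$ such that
\[
W_\ell:=(\Lambda_\ell+\Lambda'_\ell)/\Lambda_\ell\simeq(\Z/\ell)^{2j_\ell},\qquad\text{where }\Lambda_\ell=T_\ell A .
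\]
Such a collection defines a quasi-isogeny $\alpha:A\to A'$ which is an isomorphism away from $S$ and preserves principal polarizations and level structures. Sending it to $A'$ gives a second finite \'etale map $p_2:X_\kappa\to X$.

The subgroup $W_\ell\subset A[\ell]$ determines $\Lambda_\ell+\Lambda_\ell'$ and its dual $\Lambda_\ell\cap\Lambda'_\ell$. In the quotient of these two lattices, $\Lambda'_\ell$ is a complement to $\Lambda_\ell$. So the number of choices for $\Lambda'_\ell$ together with a basis of $W_\ell$ is at most
\begin{equation}\label{eq:degree}
\ell^{4gj_\ell+4j_\ell^2}\leq\ell^{4.2gj_\ell}.
\end{equation}

Let $M$ be a multiple of $r\prod_{\ell\in S}\ell^2$ and let $\Sigma=\Ag[M]$. The cover $\Agr_\kappa$ splits over $\Sigma$, and a choice of section gives two maps $p_1,p_2:\Sigma\to\Agr$ over $\Z[\zeta_M,1/M]$. We call these a \emph{Hecke pair} of type $\kappa$. The quasi-isogeny $\alpha$ identifies $p_1^*\omega$ with $p_2^*\omega$.

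\begin{lemma}\label{lem:boundary}
The $p_i$ extend to finite maps $\Sigma^*\to\Agr^*$, and the isomorphism $p_1^*\omega\simeq p_2^*\omega$ extends. On a stratum $T\subset\Sigma^*$ of genus $g-t$, both are finite \'etale maps onto strata of genus $g-t$, and $\alpha$ induces a quasi-isogeny $\alpha_T$ between the two abelian schemes pulled back to $T$. It preserves polarizations and is an isomorphism away from $S$. For $\ell\in S$, the map $\ell\alpha_T$ is integral on $\ell$-adic Tate modules, and its reduction modulo $\ell$ has rank at least $2(j_\ell-t)$.
\end{lemma}

\begin{proof}
Except for the last sentence, this is the standard description of the Hecke action on the boundary \cite[\S5.4.3, \S7.2.5]{Lan}. On the interior, $\ell\alpha$ is the map $\ell:\Lambda_\ell\to\Lambda'_\ell$, which has rank $2j_\ell$ modulo $\ell$. Along a degeneration to a point of $T$, the two Tate modules have filtrations by saturated submodules, with graded pieces of ranks $t,\,2(g-t),\,t$. The map $\ell\alpha$ respects them and induces $\ell\alpha_T$ on the middle pieces. In a block triangular matrix for $\ell\alpha$, deleting $t$ rows and $t$ columns leaves only the middle block and zeros. So the rank drops by at most $2t$.
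\end{proof}

\section{Constructing subvarieties transverse to their Hecke translates}

Let $\mathbf s$ be a tuple of sections of $\omega^w$ on a geometric fiber of $\Ag[M]^*$. We write $\Bad(\mathbf s)$ for the set of points where all the sections vanish and their differentials along the stratum are linearly dependent. Its preimage in the toroidal compactification is the locus where the sections vanish and have dependent differentials in the logarithmic cotangent bundle. Hence $\Bad(\mathbf s)$ is closed, also when $\mathbf s$ varies in a family.

\begin{defn}
Let $k=\Fpbar$. A tuple $f\in\cM_k^c$ is \emph{Hecke-transverse} if $\dim\Bad(f)\leq d-0.9g$, and
\[
\dim\Bad(p_1^*f,p_2^*f)\leq d-0.9jg
\]
for every Hecke pair of rank $j\geq1$ with $p\nmid M$.
\end{defn}

\begin{theorem}\label{thm:transverse}
In the vector bundle $(\cM^G)^c$ over $\Z[\zeta_r,1/(r|G|)]$ there is an open subscheme $U$, dense in every fiber, all of whose $\Fpbar$-points are Hecke-transverse.
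\end{theorem}

The rest of this section proves Theorem \ref{thm:transverse}. Away from the fixed locus of the correspondence we use the generality of $f$. The fixed locus itself we simply bound in dimension.

\subsection{Loci with extra endomorphisms}
The endomorphism in the next lemma may be congruent to a scalar modulo $p$, so de Rham cohomology alone will not suffice.

\begin{lemma}\label{lem:fixed}
Let $1\leq j\leq h/20$. Let $T$ be a smooth connected variety over $k=\Fpbar$ with an unramified map to $\cA_h[M]$, and let $B/T$ be the associated abelian scheme. Suppose that $\alpha\in\End(B)\otimes\Q$ preserves the polarization, and that the images of $\alpha-1$ and $\alpha+1$ both have dimension at least $j$ in each fiber. Then $\dim T\leq d_h-j(h-2j)$.
\end{lemma}

\begin{proof}
By positivity of the Rosati involution, $\alpha$ is semisimple. Let $\cO$ be the ring of integers of the field generated over $W(k)[1/p]$ by its eigenvalues, and extend the Frobenius of $W(k)$ to an automorphism $\sigma$ of $\cO$.

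We may shrink $T$ freely, so we assume that it lifts to a smooth affine formal scheme over $W(k)$. Evaluating the Dieudonn\'e crystal of $B$ on the lift \cite{BBM} and tensoring with $\cO$, we obtain a vector bundle $\mathbb H$ with a connection and a horizontal pairing, which reduces to $\cH$. The element $\alpha$ acts on $\mathbb H[1/p]$ as a horizontal isometry. For a set $\Phi$ of eigenvalues, let $\mathbb H_\Phi$ be the intersection of $\mathbb H$ with the sum of the corresponding eigenspaces. It is horizontal, and $\mathbb H/\mathbb H_\Phi$ is flat over $\cO$. After shrinking $T$ it is therefore a direct summand, and it reduces to a horizontal subbundle $\cH_\Phi\subset\cH$. We may also assume that $E_\Phi=E\cap\cH_\Phi$ has constant rank. If $\Phi^{-1}\cap\Psi=\emptyset$, then $\cH_\Phi$ is orthogonal to $\cH_\Psi$, and hence
\begin{equation}\label{eq:KS}
\langle\nabla_\theta E_\Phi,E_\Psi\rangle=0\quad\text{for every vector $\theta$ tangent to $T$.}
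\end{equation}

We now bound the rank of $E_\Phi$ from below. Let $\mathbb D$ be the Dieudonn\'e module at a closed point, tensored with $\cO$, and let $\mathbb D_\Phi\subset\mathbb D$ be the fiber of $\mathbb H_\Phi$. The $\sigma$-linear Frobenius $F$ maps $\mathbb D_\Phi$ to $\mathbb D_{\sigma\Phi}$, with cokernel killed by $p$. Let $v_\Phi$ be the valuation of the determinant of this map, normalized so that $p$ has valuation $1$. At least $v_\Phi$ of the elementary divisors are non-units. As $E$ is the kernel of $F$ on $\cH$, it follows that $E_\Phi$ has rank at least $v_\Phi$. If $\Phi$ is stable under Galois conjugation over $\Q$, then $v_\Phi$ is the dimension of the corresponding isogeny factor of $B$.

Let $h_\pm\leq h-j$ be the dimension of the factor on which $\alpha=\pm1$. Suppose first that one of these, say $h_+$, is at least $j$. Apply \eqref{eq:KS} with $\Phi=\{1\}$ and with $\Psi$ the set of all other eigenvalues. We find that the tangent vectors of $T$, viewed as symmetric forms, vanish on $E_1\times E_2$ for some subspaces of dimensions $a$ and $h-a$, where $j\leq a\leq h/2$. The kernel of $E_1\otimes E_2\to\Sym^2E$ is $\wedge^2(E_1\cap E_2)$. Therefore
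\[
d_h-\dim T\geq a(h-a)-\tbinom a2\geq a(h-3a/2)\geq j(h-2j),
\]
where the last step follows by concavity from the cases $a=j$ and $a=h/2$.

Otherwise, $h_0=h-h_+-h_-$ exceeds $h-2j$. Write the set of eigenvalues other than $\pm1$ as $\Phi\sqcup\Phi^{-1}$, and choose $n\geq1$ such that $\sigma^n$ fixes every eigenvalue. Computing the valuation of $\det F^n$ gives
\[
\sum_{i=0}^{n-1}\bigl(v_{\sigma^i\Phi}+v_{\sigma^i\Phi^{-1}}\bigr)=nh_0 .
\]
After changing $\Phi$ we may thus assume that $v_\Phi\geq h_0/2$. Now \eqref{eq:KS} with $\Psi=\Phi$ gives $d_h-\dim T\geq h_0^2/8\geq jh$.
\end{proof}

\subsection{Hessians}
A \emph{frame} at a point of $\cA_h[M]$ is a symplectic basis $\omega_1,\dots,\omega_h,\eta_1,\dots,\eta_h$ of $\cH$ with $\omega_i\in E$. Frames form a smooth scheme of relative dimension $2h^2+h$ over $\Z[\zeta_M,1/M]$. This scheme carries the higher Ramanujan vector fields $v_{ij}$, $i\leq j$, of Fonseca \cite[\S5]{Fo}. They are characterized by the conditions that $\nabla_{v_{ij}}$ sends $\omega_i$ to $\eta_j$, sends $\omega_j$ to $\eta_i$, and kills the other members of the tautological frame. At each frame they project to a basis of the tangent space of $\cA_h[M]$.

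A local section $\phi$ of $\omega^w$ is a function on frames. For a frame $\xi$ at $x$, let $\Hess_\xi(\phi)$ be the $d_h\times d_h$ matrix $\bigl(v_{ij}v_{i'j'}\phi\bigr)(\xi)$. We need three properties, all of which follow directly from the definition.
\begin{enumerate}
\item $\Hess_\xi(\phi)$ is linear in $\phi$ and depends only on $\phi$ modulo $\mathfrak m_x^3$.
\item If $\phi$ and $d\phi$ vanish at $x$, it is the usual Hessian. Its kernel then contains the tangent space at $x$ of the scheme $\phi=d\phi=0$.
\item It is compatible with \'etale pullback, and with the identification of frames induced by a prime-to-$p$ quasi-isogeny which preserves polarizations.
\end{enumerate}

\subsection{Proof of Theorem \ref{thm:transverse}}
Let $x$ be a geometric point of $\Agr^*$, and let $\Theta_x$ be the subspace of the tangent space to its stratum fixed by the stabilizer $G_x$. Since $|G|$ is invertible, the fixed locus of $G_x$ in the stratum is smooth, with tangent space $\Theta_x$ at $x$. So in each fiber, the points with $\dim\Theta_x<d/2$ form a set of dimension less than $d/2$.

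\emph{Construction of $U$.} Consider data $(\xi_1,\xi_2,a,b)$ over an algebraically closed field $k$. Here $\xi_1,\xi_2$ are frames at points $x_1,x_2$ of strata of the same genus $h$, with $x_2\notin Gx_1$, and $a,b\in k^c$ with $a\neq0$. These data form a variety of dimension at most $4g^2+2g+2c$. The frame $\xi_1$ identifies $\Theta=\Theta_{x_1}$ with a subspace of $k^{d_h}$. Call $f\in(\cM_k^G)^c$ \emph{degenerate} if, for some such data, the bilinear form
\begin{equation}\label{eq:hess}
\bigl(\Hess_{\xi_1}(a\cdot f)+\Hess_{\xi_2}(b\cdot f)\bigr)\big|_{\Theta}
\end{equation}
has corank at least $4g$.

Fix the data. Any quadratic form on $\Theta$ extends to a $G_{x_1}$-invariant quadratic form on the tangent space of the stratum, and $G_{x_1}$ acts trivially on the fiber of $\omega^w$. By averaging over $G$, we find an invariant modular form which vanishes modulo $\mathfrak m^3_{x_2}$, and whose restriction to the stratum of $x_1$ equals this quadratic form modulo $\mathfrak m_{x_1}^3$. So the image of the linear map sending $f$ to \eqref{eq:hess} contains the space $\mathcal Q$ of Hessians of quadratic forms on $\Theta$. This is the space of symmetric forms, or of alternating forms in characteristic $2$.

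Let $n=\dim\Theta$ and $s=4g$. Inside any coset of $\mathcal Q$, the forms whose right kernel contains a given $s$-dimensional subspace have codimension at least $s(n-s)+\binom s2$. Those of corank at least $s$ therefore have codimension at least $\binom s2=8g^2-2g$. This exceeds the dimension of the space of data. Hence the degenerate $f$ form a constructible set which is not dense in any fiber. As the base is a Dedekind scheme, its closure contains no fiber. We let $U$ be the complement of this closure.

\emph{Points off the fixed locus.} Let $f\in U(k)$ with $k=\Fpbar$. Fix a Hecke pair of rank $j$ and a stratum $T\subset\Sigma^*_k$ of genus $g-t$. If $z\in T$ lies in $\Bad(p_1^*f,p_2^*f)$, then for some $(a:b)\in\mathbb P^{2c-1}$ the section
\[
\phi=p_1^*(a\cdot f)+p_2^*(b\cdot f)
\]
on $T$ satisfies $\phi=d\phi=0$ at $z$. Here we use $\alpha_T$ to identify the two Hodge bundles. Suppose that the points $x_i=p_i(z)$ lie in different $G$-orbits and that $\dim\Theta_{x_i}\geq d/2$ for $i=1,2$. By symmetry assume that $a\neq0$. By property (3), the Hessian of $\phi$ at $z$ is $\Hess_{\xi_1}(a\cdot f)+\Hess_{\xi_2}(b\cdot f)$, for frames $\xi_i$ which correspond under $\alpha_T$. As $f$ is not degenerate, this Hessian has rank greater than $d/2-4g$. By property (2), the scheme $\phi=d\phi=0$ has dimension less than $d/2+4g$ at $z$.

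We now let $(a:b)$ vary, and put back the points where some $\dim\Theta_{x_i}<d/2$. We conclude that the bad points with $p_2(z)\notin Gp_1(z)$ form a set of dimension at most $d/2+4g+2c$, which is less than $d-0.9jg$. The same argument with $b=0$ bounds $\Bad(f)$.

\emph{The fixed locus.} Let $T'$ be an irreducible component of the set of $z\in T$ with $p_2(z)\in Gp_1(z)$. The stratum $T$ has codimension $d-d_{g-t}\geq t(g-t)$, and this codimension increases with $t$. If $t\geq j$, it is at least $j(g-j)$ and we are done.

Suppose that $t<j$. Over a smooth variety \'etale over $T'$, the two abelian schemes are isomorphic with their polarizations, so $\alpha_T$ becomes a self-quasi-isogeny $\alpha$. Choose $\ell$ with $j_\ell=j$. On the Tate module we have $\ell(\alpha\pm1)\equiv\ell\alpha\pmod\ell$. By Lemma \ref{lem:boundary}, the images of $\alpha\pm1$ therefore have dimension at least $j-t$. Since $j-t\leq(g-t)/20$, Lemma \ref{lem:fixed} gives
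\[
d-\dim T'\geq t(g-t)+(j-t)(g-2j+t)\geq j(g-2j)\geq0.9jg .
\]
This completes the proof. \qed

\section{Counting points on intersections of Hecke translates}

In this section $X$ is a twist of $\Agr$ over $\F_q$, and $k=\overline\F_q$. We fix a Hecke-transverse $f\in\cM_k^c$ whose zero scheme $D\subset X_k$ is defined over $\F_q$. Cohomology is geometric, with coefficients in $\Ql$ for a prime $\lambda\mid r$. We write $b(Y)=\sum_i\dim H^i_c(Y)$.

Let $\kappa$ be a type, possibly empty, whose primes do not divide $q$. A \emph{congruence cover} is a finite \'etale map $Z\to X_\kappa$ over $\F_q$ such that $p_1:Z\to X$ splits over $\Ag[M]_k$ for some $M$ prime to $q$. We write $\Delta$ for the degree of $Z$ over $X$. Each component of $Z_k$ has the form $\Sigma_k/H$. Here $\Sigma=\Ag[M]$ carries a Hecke pair of type $\kappa$, and $H$ is a group of deck transformations which preserves $p_1$, $p_2$ and $\alpha$.

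We will use Deligne's weak Lefschetz theorem \cite[Corollary A.5]{Ka93}: if $Y$ is smooth of pure dimension $n$ and quasi-finite over a projective space, and $Y'$ is the preimage of a general hyperplane, then $H^i(Y)\to H^i(Y')$ is an isomorphism for $i<n-1$. If the map to projective space is unramified, then $Y'$ is smooth by Bertini's theorem. By Lemma \ref{lem:boundary}, the maps $p_i$ are unramified on every stratum.

\subsection{Betti numbers}
It is essential that our bounds be linear in $\Delta$.

\begin{lemma}\label{lem:lisse}
Let $\mathbf s$ be a tuple of $e=O(1)$ sections of the form $p_1^*\phi+p_2^*\phi'$, where $\phi,\phi'$ are modular forms of weight $w$ over an algebraically closed extension of $k$. Suppose that $\Bad(\mathbf s)\subset\Sigma^*$ is empty, and let $Y\subset\Sigma/H$ be the zero scheme of $\mathbf s$. Then $H^i(\Sigma/H)\to H^i(Y)$ is an isomorphism for $i<d-e$, and $b(Y)\ll\deg(\Sigma/H\to\Agr)$.
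\end{lemma}

\begin{proof}
The tuples with $\Bad(\mathbf s)=\emptyset$ form an open subscheme $\mathcal U$ of the vector bundle $(\cM\oplus\cM)^e$ over $\Z[\zeta_M,1/M]$. In particular $\mathcal U$ is connected. Over $\mathcal U$, the zero scheme in the toroidal compactification is smooth and proper, and it meets the boundary in a relative normal crossings divisor. The cohomology groups of the zero schemes in $\Sigma$ therefore form lisse sheaves on $\mathcal U$, compatibly with base change \cite[Th.\ finitude, Appendice]{De77}. The same holds for the cohomology of $\Sigma$, and for $H$-invariants. So it suffices to check both claims at one geometric point of $\mathcal U$.

We take $\mathbf s=p_1^*\mathbf t$, where $\mathbf t$ is a tuple of complex modular forms with algebraically independent coordinates, chosen independently of $\Sigma$. The first claim follows from the weak Lefschetz theorem. For the second, $Y$ is now a covering space, of the stated degree, of the fixed complex variety $\{\mathbf t=0\}\subset\Agr$. The latter has the homotopy type of a finite complex.
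\end{proof}

\begin{lemma}\label{lem:betti}
If $Y$ is one of the subschemes $Z$, $p_1^{-1}D$ or $p_1^{-1}D\cap p_2^{-1}D$ of a congruence cover $Z$, then $b(Y)\ll\Delta$.
\end{lemma}

\begin{proof}
Embed $X_k$ in projective space using $\omega^w$. For a complex $K$ on $X_k$, Sawin's complexity $\cx(K)$ is the maximum of $\sum_i\dim H_c^i(X\cap\Pi,K)$, where $\Pi$ runs over generic linear subspaces of each dimension, including the whole space. By \cite[\S5]{QST} we have $\cx(K\otimes K')\ll\cx(K)\cx(K')$, with a constant depending only on the dimension of the projective space. The constant sheaves on $X$ and $D$ have bounded complexity, by Katz's bounds \cite{Ka01}.

For closed subschemes $Y_1,Y_2\subset X$, put $b(Y_1,Y_2)=b(p_1^{-1}Y_1\cap p_2^{-1}Y_2)$. Let $K_i$ be the constant sheaf on $Y_i$. Applying Sawin's inequality to $K_1\otimes p_{1*}p_2^*K_2$ gives
\[
b(Y_1,Y_2)\ll\cx(K_1)\max_\Pi b(X\cap\Pi,Y_2).
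\]
Now do the same in the second variable. For $Y_1,Y_2\in\{X,D\}$ we get $b(Y_1,Y_2)\ll\max b(X\cap\Pi,X\cap\Pi')$, with $\Pi$ and $\Pi'$ independent and generic. By Bertini's theorem on each stratum, Lemma \ref{lem:lisse} applies to the right hand side.
\end{proof}

\subsection{Point counts}
The next argument follows the pattern of the estimate of Hooley and Katz \cite{Ho} for singular complete intersections.

\begin{proposition}\label{prop:count}
Let $Z$ be a congruence cover. Then
\[
\#(p_1^{-1}D)(\F_q)=q^{-c}\bigl(\#Z(\F_q)+O(\Delta q^{d-1})\bigr).
\]
If $\kappa$ has rank $j\geq1$, then also
\[
\#(p_1^{-1}D\cap p_2^{-1}D)(\F_q)=q^{-2c}\bigl(\#Z(\F_q)+O(\Delta q^{d-0.45jg+c+1})\bigr).
\]
\end{proposition}

\begin{proof}
Let $Y$ be the scheme in question. It is cut out by a tuple $\mathbf s$ of $e=c$ or $e=2c$ sections. Put $j=1$ in the first case. In both cases put
\[
n=d-e,\qquad s=\lfloor d-0.9jg\rfloor,\qquad n'=n-s-1 .
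\]
Then $\dim\Bad(\mathbf s)\leq s$ on every component. Let $Y^\circ\subset Y$ be the open subscheme where $Y$ is smooth of dimension $n$. It is defined over $\F_q$, and it is the complement of the bad locus.

Add to $\mathbf s$ the pullbacks under $p_1$ of $s+1$ general forms over $k$. These have no common zero on $\Bad(\mathbf s)$, so by Bertini's theorem the longer tuple has empty bad locus. Let $Y'\subset Y^\circ_k$ be its zero scheme. For $i<n'$, the map $H^i(Z)\to H^i(Y')$ is an isomorphism by Lemma \ref{lem:lisse}, and $H^i(Y^\circ)\to H^i(Y')$ is an isomorphism by the weak Lefschetz theorem. Hence the Frobenius-equivariant map $H^i(Z)\to H^i(Y^\circ)$ is an isomorphism for $i<n'$.

In this range $2n-i>2s+1$, so $H_c^{2n-i}(Y^\circ)=H_c^{2n-i}(Y)$. By Poincar\'e duality, the trace of Frobenius on this group is $q^{-e}$ times its trace on $H_c^{2d-i}(Z)$. In the remaining degrees we use Lemma \ref{lem:betti} and Deligne's bound \cite{De80} of $q^{i/2}$ for the eigenvalues on $H^i_c$. The trace formula gives
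\[
\#Y(\F_q)=q^{-e}\bigl(\#Z(\F_q)+O(\Delta q^{d-n'/2})\bigr).
\]
Since $n'\geq0.9jg-2c-1$, both claims follow.
\end{proof}

\begin{corollary}\label{cor:cheb}
Let $\ell,\ell'\leq2q^\epsilon$ be distinct primes not dividing $qr$. Let $\Omega$ be a conjugation-invariant set of elements of $\GSp_{2g}(\Z/\ell\ell')$ with multiplier $q$, and let $\rho=|\Omega|/|\Sp_{2g}(\Z/\ell\ell')|$. The number of points whose Frobenius lies in $\Omega$ is $q^d(\rho+O(q^{-1/4}))$ in $X(\F_q)$, and $q^{d-c}(\rho+O(q^{-1/4}))$ in $D(\F_q)$.
\end{corollary}

\begin{proof}
For $\gamma\in\Omega$, let $Z_\gamma\to X$ be the twist of $\Ag[r\ell\ell']$ whose rational points are the points of $X(\F_q)$ with a symplectic basis of $A[\ell\ell'](k)$ in which Frobenius has matrix $\gamma$. It is geometrically irreducible, and $\Delta\ll q^{6g^2\epsilon}\leq q^{1/4}$. By Lemma \ref{lem:betti} it has $q^d(1+O(q^{-1/4}))$ rational points. Now apply Proposition \ref{prop:count}, sum over $\gamma$, and divide by $|\Sp_{2g}(\Z/\ell\ell')|$.
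\end{proof}

\section{Hecke operators on an isogeny class}

We keep the twist $X$. By Tate's theorem, the $\F_q$-isogeny classes $I\subset X(\F_q)$ are the level sets of the characteristic polynomial of Frobenius, which we denote by $P_I$. We write $\langle\ ,\ \rangle_I$ for the standard inner product of real functions on $I$.

\subsection{The operators}
Fix a prime $\ell\nmid qr$ and an integer $j_\ell$. For a monic irreducible $\varphi\in\F_\ell[T]$ of degree $2j_\ell$, let $\varphi^*$ be the monic polynomial whose roots are the numbers $q/y$ with $\varphi(y)=0$. We call $\varphi$ \emph{admissible} if $\varphi\neq\varphi^*$. We call a point of $X_\kappa(\F_q)$ \emph{admissible} if, for each $\ell\in S$, the characteristic polynomial of Frobenius on $W_\ell$ is irreducible and admissible.

For $\kappa=(\{\ell\},j_\ell)$, let $\tau_\ell$ be the matrix indexed by $X(\F_q)$ whose $(x,x')$ entry is the number of admissible points with $p_1=x$ and $p_2=x'$. Define $a_\ell(I)$ to be the number of admissible factors of $P_I\bmod\ell$ if this polynomial is separable, and to be $0$ otherwise. Thus $0\leq a_\ell(I)\leq g$.

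\begin{lemma}\label{lem:ops}
\begin{enumerate}
\item The $\tau_\ell$ are symmetric, preserve isogeny classes, and commute for distinct $\ell$. The entries of $\prod_{\ell\in S}\tau_\ell$ count the admissible points of $X_\kappa(\F_q)$.
\item The row of $\tau_\ell$ indexed by $x$ has sum $\sum_\varphi s_\varphi(x)$. Here $\varphi$ runs over admissible polynomials, and $s_\varphi(x)$ is the number of Frobenius-stable subgroups of $A_x[\ell]$ with characteristic polynomial $\varphi$.
\item If $P_I$ is separable modulo $\ell$, then on $I$ we have $\tau_\ell1=a_\ell(I)$ and $\|\tau_\ell\|\leq g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Inverting $\alpha$ replaces $W_\ell$ by $\Lambda_\ell/(\Lambda_\ell\cap\Lambda'_\ell)$, which is its Cartier dual. This replaces $\varphi$ by $\varphi^*$, so $\tau_\ell$ is symmetric. The rest of (1) holds because modifications at different primes are independent.

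For (2), decompose Frobenius-stable lattices into their primary parts, indexed by the irreducible factors of $P_I\bmod\ell$. The $\varphi$-part is paired with the $\varphi^*$-part. If $W_\ell$ has admissible characteristic polynomial $\varphi$, then $\Lambda'_\ell$ must be obtained by enlarging the $\varphi$-part of $\Lambda_\ell$ by $W_\ell$, shrinking the $\varphi^*$-part dually, and leaving the other parts alone. Conversely this recipe always gives an admissible point.

In the situation of (3), $s_\varphi$ is $1$ if $\varphi$ divides $P_I\bmod\ell$ and $0$ otherwise. A symmetric non-negative matrix has norm at most its largest row sum.
\end{proof}

\subsection{Primes dividing the discriminant}
If $P_I$ is not separable modulo $\ell$, then $s_\varphi(x)$ can be a large power of $\ell$. We show that it is still bounded on average over $I$. The passage from lattices to ideals below is as in Yun \cite{Yun}, and the comparison of generators with the socle is familiar from the theory of punctual Hilbert schemes \cite{ES}.

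\begin{lemma}\label{lem:local}
Let $\ell\geq4g$. Let $P\in\Z_\ell[T]$ be monic of degree at most $2g$, with non-zero discriminant, and suppose that its reduction is a power of an irreducible polynomial $\varphi$. Put $R=\Z_\ell[T]/(P)$ and $K=R[1/\ell]$, and let $\nu$ be the length of the $R$-module $\cO_K/R$. For an $R$-lattice $\Lambda\subset K$, let $s(\Lambda)$ be the number of $R$-lattices containing $\Lambda$ with simple quotient. Then the average of $s$ over $\mathcal X=\{\Lambda:\cO_K\Lambda=\cO_K\}$ is at most $2^{\nu+2}$.
\end{lemma}

\begin{proof}
Let $Q$ be the size of the residue field of $R$, and give $\cO_K$ volume $1$. There are at most $2g$ maximal ideals in $\cO_K$, and each meets $\Lambda\in\mathcal X$ in a subgroup of index at least $Q$. So $\vol(\Lambda\cap\cO_K^\times)\geq\frac12\vol(\Lambda)$. If $\psi$ is an $\cO_K^\times$-invariant function on $\mathcal X$, then integrating over pairs $(\Lambda,u)$ with $u\in\Lambda\cap\cO_K^\times$ gives
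\[
\sum_{\Lambda\in\mathcal X}\psi(\Lambda)=\vol(\cO_K^\times)\sum_{R\subset\Lambda\subset\cO_K}\frac{\psi(\Lambda)}{\vol(\Lambda\cap\cO_K^\times)} .
\]
We use this with $\psi=s$, and also with $\psi=1$, where we keep only the term $\Lambda=R$. It follows that the average of $s$ is at most
\[
2\sum_{R\subset\Lambda\subset\cO_K}\frac{s(\Lambda)}{[\Lambda:R]} .
\]

The ring $R$ is Gorenstein, so $\Lambda\mapsto(R:\Lambda)$ is an inclusion-reversing involution on lattices which preserves indices. Moreover, $R$ is a quotient of the completion $R_0$ of $\Z_\ell[T]$ at $(\ell,\varphi)$, which is a regular local ring of dimension two. Let $n_i$ be the number of pairs of ideals $J'\subset J\subset R_0$ of colengths $i+1$ and $i$. The average is then at most $2\sum_{i=0}^\nu n_iQ^{-i}$.

We have $n_0=1$. Let $J$ have colength $i\geq1$ and be minimally generated by $\mu\geq2$ elements. The minimal free resolution $0\to R_0^{\mu-1}\to R_0^\mu\to R_0$ shows that the socle of $R_0/J$ has dimension $\mu-1$. So $J$ contains $(Q^\mu-1)/(Q-1)$ ideals of colength $i+1$, and is contained in $(Q^{\mu-1}-1)/(Q-1)$ ideals of colength $i-1$. The ratio is at most $Q+1$. Hence $n_i\leq(Q+1)n_{i-1}$, so $n_i\leq(2Q)^i$, and the lemma follows.
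\end{proof}

\begin{proposition}\label{prop:average}
There is a constant $C$, depending only on $g$, with the following property. Suppose that $P_I$ has non-zero discriminant, and that every $\ell\in S$ is at least $\max(q^\epsilon,4g)$. Then
\[
\Bigl\langle\prod_{\ell\in S}\tau_\ell1,1\Bigr\rangle_I\leq C^{|S|}|I| .
\]
\end{proposition}

\begin{proof}
The row sums of $\prod\tau_\ell$ are the products of the row sums of the $\tau_\ell$. By Lemma \ref{lem:ops}(2) and induction on $|S|$, it suffices to show that $\sum_Is_\varphi\psi\ll\sum_I\psi$. Here $\varphi$ is one of the at most $g$ admissible factors of $P_I\bmod\ell$, and $\psi\geq0$ depends only on the Tate modules at primes other than $\ell$.

Let $P$ be the $\varphi$-primary factor of $P_I$ over $\Z_\ell$, and use the notation of Lemma \ref{lem:local}. The discriminant of $P_I$ is a non-zero integer of size $q^{O(1)}$, and $\ell\geq q^\epsilon$, so $\nu=O(1)$.

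Fix $x\in I$. The $\varphi$-part of $V_\ell A_x$ is free of rank one over $K$. Each $R$-lattice $\Lambda$ in it defines a point $x_\Lambda\in I$: we replace the $\varphi$-part of $T_\ell A_x$ by $\Lambda$, replace the $\varphi^*$-part by the dual of $\Lambda$, and change nothing else. As $x$ varies, the sets $\{x_\Lambda\}$ partition $I$ into blocks. The function $\psi$ is constant on each block, and $s_\varphi(x_\Lambda)=s(\Lambda)$.

The block of $x$ is the quotient of the set of lattices by a group $\Gamma$ of self-quasi-isogenies of $A_x$ over $\F_q$. This group acts through $K^\times$. It acts freely, because points of $X$ have no non-trivial automorphisms. In particular it acts freely on the $\cO_K$-lattices. Sorting lattices $\Lambda$ according to $\cO_K\Lambda$, we see that the block is a disjoint union of copies of $\mathcal X$. Now apply Lemma \ref{lem:local}.
\end{proof}

\section{Proofs of the main theorems}

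All the results in the introduction follow from the next statement.

\begin{theorem}\label{thm:key}
Let $X$ be a twist of $\Agr$ over $\F_q$. Let $D\subset X$ be the zero scheme of a Hecke-transverse $c$-tuple, and suppose that $D$ is defined over $\F_q$. Then
\[
\sum_{I\subset X(\F_q)}\Bigl|\,|I\cap D|-q^{-c}|I|\,\Bigr|\ll q^{d-c-\delta}.
\]
\end{theorem}

We may assume that $q$ is large.

\subsection{The amplifier}
For $1\leq j\leq g/20$ let $m_j=\lfloor1/(19j\epsilon)\rfloor$, and let $m=\sum_jm_j$. Put
\[
L=q^\epsilon,\qquad N=\lfloor L/(4m\log L)\rfloor .
\]
Since $g\geq10^{10c}$, we have $\sum_{j\leq g/20}1/j\geq\log(g/20)\geq20c$. Hence $\epsilon m\geq20c/19-\epsilon g\geq c+1/20$, and so
\begin{equation}\label{eq:gain}
N^{m-1}\gg q^c .
\end{equation}

Among the primes in $[L,2L]$ not dividing $qr$, choose disjoint sets $\cL_1,\dots,\cL_m$ of size $N$, and one further prime $\ell_0$. Label the sets so that exactly $m_j$ of them have label $j$, and for $\ell\in\cL_i$ let $j_\ell$ be the label of $\cL_i$. Our amplifier is
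\[
\mathsf A=\prod_{i=1}^m\Bigl(g^2N+\sum_{\substack{\ell,\ell'\in\cL_i\\ \ell\neq\ell'}}\tau_\ell\tau_{\ell'}\Bigr).
\]
Let $\beta(I)$ be the number obtained from this expression by replacing each $\tau_\ell$ with $a_\ell(I)$. We call $I$ \emph{good} if $P_I$ is separable modulo $\ell_0$, and we write $\sum'$ for a sum over good classes.

\begin{lemma}\label{lem:lower}
For every $I$ we have $\langle\mathsf A1_D,1_D\rangle_I\geq\beta(I)\,|I\cap D|^2/|I|$.
\end{lemma}

\begin{proof}
On $I$, put $\tilde\tau_\ell=\tau_\ell$ if $P_I$ is separable modulo $\ell$, and $\tilde\tau_\ell=0$ otherwise. Define $\tilde{\mathsf A}$ like $\mathsf A$, using the $\tilde\tau_\ell$. The entries of $\mathsf A-\tilde{\mathsf A}$ are non-negative. The $i$th factor of $\tilde{\mathsf A}$ equals
\[
\Bigl(\sum_{\ell\in\cL_i}\tilde\tau_\ell\Bigr)^2+\sum_{\ell\in\cL_i}\bigl(g^2-\tilde\tau_\ell^2\bigr),
\]
which is positive semi-definite by Lemma \ref{lem:ops}. The factors commute, so $\tilde{\mathsf A}$ is positive semi-definite. The constant function is an eigenvector of $\tilde{\mathsf A}$ with eigenvalue $\beta(I)$. Projecting $1_D$ onto it gives the result.
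\end{proof}

\begin{lemma}\label{lem:upper}
We have
\[
q^{2c}\sideset{}{'}\sum_I\langle\mathsf A1_D,1_D\rangle_I\leq\sideset{}{'}\sum_I\beta(I)|I|+O(N^{2m-1}q^d).
\]
\end{lemma}

\begin{proof}
Expand $\mathsf A$ into monomials. The coefficients have sum $O(N^{2m})$. The constant term contributes $O(N^mq^{d+c})$ to the left hand side, which is acceptable by \eqref{eq:gain}.

Every other monomial has the form $\tau=\prod_{\ell\in S}\tau_\ell$ for a type $\kappa$ of some rank $j\geq1$. The set $S$ contains at most two primes from each $\cL_i$ with label at most $j$, and none from the others. Therefore
\begin{equation}\label{eq:cost}
\epsilon\sum_{\ell\in S}j_\ell\leq2\epsilon\sum_{j'\leq j}j'm_{j'}\leq\frac{2j}{19}.
\end{equation}
Let $\mathcal G=\GL_{2g}(\F_{\ell_0})\times\prod_{\ell\in S}\GL_{2j_\ell}(\F_\ell)$. Bases of $A[\ell_0]$ and of the $W_\ell$ form a $\mathcal G$-torsor over $X_\kappa$. For $\gamma\in\mathcal G$, let $Z_\gamma$ be the twist of this torsor whose rational points are the points of $X_\kappa(\F_q)$ with bases in which Frobenius acts by $\gamma$. It is a congruence cover, and by \eqref{eq:degree} and \eqref{eq:cost} its degree satisfies
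\[
\Delta\ll q^{4g^2\epsilon+8.4jg/19}\leq q^{0.443jg+1}.
\]
Since $0.007g\geq c+3$, Proposition \ref{prop:count} shows that on $Z_\gamma$ we have
\[
q^{2c}\,\#(p_1^{-1}D\cap p_2^{-1}D)(\F_q)=\#Z_\gamma(\F_q)+O(q^{d-1}).
\]
Being admissible and lying over a good class are conditions on $\gamma$. We sum over the $\gamma$ which satisfy them and divide by $|\mathcal G|$, obtaining
\[
q^{2c}\sideset{}{'}\sum_I\langle\tau1_D,1_D\rangle_I=\sideset{}{'}\sum_I\langle\tau1,1\rangle_I+O(q^{d-1}).
\]
Summed over all monomials, these errors are $O(N^{2m}q^{d-1})$, which is acceptable.

It remains to show that $\langle\mathsf A1,1\rangle_I\leq\bigl(\beta(I)+O(N^{2m-1})\bigr)|I|$ for good $I$. The discriminant of $P_I$ is non-zero and of size $q^{O(1)}$, so only $O(1)$ of our primes divide it. By Lemma \ref{lem:ops}(3), the monomials which avoid these primes contribute exactly $\beta(I)|I|$. The coefficients of the other monomials have sum $O(N^{2m-1})$, and for each of them $\langle\tau1,1\rangle_I\ll|I|$ by Proposition \ref{prop:average}.
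\end{proof}

Next we show that $\beta$ is essentially constant. This is Tur\'an's variance argument. We regard functions of $I$ as functions on $X(\F_q)$.

\begin{lemma}\label{lem:turan}
There is a number $\beta_0\asymp N^{2m}$ with the following property. Let $v=\beta/\beta_0$ on good classes and $v=0$ elsewhere. Then the averages of $|v-1|$ over $X(\F_q)$ and over $D(\F_q)$ are both $O(N^{-1/2})$.
\end{lemma}

\begin{proof}
Consider the $\ell^g$ monic polynomials $P\in\F_\ell[T]$ of degree $2g$ which satisfy $T^{2g}P(q/T)=q^gP(T)$. By Chavdarov \cite[Theorem 3.5]{Ch}, each is the characteristic polynomial of a proportion $\ell^{-g}(1+O(1/\ell))$ of the elements of $\GSp_{2g}(\F_\ell)$ with multiplier $q$. Only $O(\ell^{g-1})$ of them are inseparable. There are $\gg\ell^{2j_\ell}$ admissible $\varphi$, and each $\varphi\varphi^*$ divides $\ell^{g-2j_\ell}$ of the $P$. So the mean $\mu_\ell$ of $a_\ell$ over the elements with multiplier $q$ satisfies $\mu_\ell\asymp1$. We set $\beta_0=\prod_i\bigl(\sum_{\ell\in\cL_i}\mu_\ell\bigr)^2$.

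Let $\mathbb E$ denote either of the two averages. Corollary \ref{cor:cheb} gives $\mathbb E\,(a_\ell-\mu_\ell)(a_{\ell'}-\mu_{\ell'})\ll q^{-1/4}$ for $\ell\neq\ell'$, and hence
\[
\mathbb E\,\Bigl|\sum_{\ell\in\cL_i}(a_\ell-\mu_\ell)\Bigr|^2\ll N .
\]
The $a_\ell$ are bounded, and $\beta=\prod_i\bigl(\sum_{\ell\in\cL_i}a_\ell\bigr)^2+O(N^{2m-1})$. It follows that $\mathbb E\,|\beta-\beta_0|\ll N^{2m-1/2}$. Finally, Corollary \ref{cor:cheb} shows that the proportion of points whose class is not good is $O(1/L)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}
For $x\in I$, put $u(x)=q^c|I\cap D|/|I|$. All sums below are over $X(\F_q)$. By Lemmas \ref{lem:lower} and \ref{lem:upper},
\[
\sum vu^2\leq\sum v+O(q^d/N).
\]
If $\psi$ is constant on isogeny classes, then $\sum\psi u=q^c\sum\psi1_D$. So Lemma \ref{lem:turan} and Corollary \ref{cor:cheb} show that $\sum v$ and $\sum vu$ both equal $q^d(1+O(N^{-1/2}))$, and that $\sum|v-1|(u+1)\ll q^dN^{-1/2}$. Expanding the square, we get
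\[
\sum v(u-1)^2\ll q^dN^{-1/2}.
\]
By the Cauchy--Schwarz inequality,
\[
\sum|u-1|\leq\sum v|u-1|+\sum|v-1|(u+1)\ll q^dN^{-1/4}\ll q^{d-\epsilon/5}.
\]
The left hand side is $q^c\sum_I\bigl||I\cap D|-q^{-c}|I|\bigr|$, and $\delta=\epsilon/5$. \qed

\subsection{Proofs of Theorems \ref{thm:main}, \ref{thm:level} and \ref{thm:Q}}
Theorem \ref{thm:level} follows from Theorem \ref{thm:transverse} with $G$ trivial, together with Theorem \ref{thm:key}.

For Theorem \ref{thm:main}, take $c=1$ and $G=\Sp_{2g}(\Z/r)$, where $r\neq p$ is an odd prime such that $p$ does not divide $|G|=r^{g^2}\prod_{i\leq g}(r^{2i}-1)$. Since $p>2g+1$, any odd prime which is a primitive root modulo $p$ will do. For $p>3^{2g}$ we take $r=3$, so only finitely many values of $r$ are needed. By Koecher's principle, $\cM^G_{\Fpbar}$ is the space of forms of level one. Let $U$ be given by Theorem \ref{thm:transverse}, and let $f\in U(\Fpbar)$ be defined over $\F_q$.

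The divisor of $f$ pulls back to a divisor over $\F_q$ on every twist $X$. By Theorem \ref{thm:key}, the classes $I\subset X(\F_q)$ which miss it have total size $O(q^{d-\delta})$. There are boundedly many twists, and every principally polarized $A$ over $\F_q$ gives a rational point on the twist with $\Xi=A[r]$. This proves Theorem \ref{thm:main}.

For Theorem \ref{thm:Q}, take $r=3$. If $f$ lies in the generic fiber of $U$, then its reduction lies in $U$ for all but finitely many $p$. Our constants do not depend on $p$, and there are $\gg p^d$ principally polarized abelian varieties over $\F_p$. The theorem follows. \qed

\end{document}
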